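\documentclass[11pt, reqno]{article}
\usepackage[margin=1.25in]{geometry}
\usepackage{parskip}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\tr}{\mathsf{T}}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Cov}{Cov}

\title{A strong characterization of the half-space Airy line ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study infinite systems of noncolliding Brownian paths on a half-line that interact in pairs at the origin. The main examples are the critical and the pinned half-space Airy line ensembles. Assuming only that the top path falls faster than linearly, we obtain: (i) a Pfaffian formula for the moments of linear statistics, (ii) a proof that the system is a mixture of rescaled and shifted half-space Airy line ensembles and, as a consequence, (iii) the half-space counterpart of the Aggarwal--Huang characterization of the Airy line ensemble.
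\end{abstract}

\section{Introduction}

A Brownian Gibbs line ensemble is an infinite stack of random curves that behave, inside every window, like Brownian bridges conditioned not to collide. The best known example is the parabolic Airy line ensemble \cite{CH}. Aggarwal and Huang \cite{AH} proved that, up to an affine shift, it is the only example on the real line whose top curve follows the appropriate parabola. Their theorem turns tightness results for growth models into convergence results, with no need for multi-point formulas.

Growth models in a half-space lead to ensembles on $[0,\infty)$ whose curves interact in pairs at the origin. The expected limits are the half-space Airy line ensembles of Dimitrov and Yang \cite{DY} and the pinned version of Dimitrov, Serio and Yang \cite{DSY}. Das and Serio \cite{DS} showed that the half-space KPZ line ensemble is tight under KPZ scaling, and that its subsequential limits are approximately parabolic and have a one-sided Brownian Gibbs property. The question is whether these properties identify the limit. The theorem of \cite{AH} requires an ensemble on the whole line, and to our knowledge no half-space version has been proved for any boundary parameter.

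This article proves one for all boundary parameters, the pinned case included. We do not assume that the top curve is parabolic. It is enough that it falls faster than linearly, and the parabola is then part of the conclusion.

We first define the ensembles, then state the characterization, and finally describe the formula behind it.

\subsection{The half-space Gibbs property}

Let $\alpha\in\R$, $T>0$ and $y_1>\cdots>y_{2n}$. Let the boundary $f:[0,T]\to\R$ be continuous with $f(T)<y_{2n}$, or let $f\equiv-\infty$. Run independent standard Brownian motions $L_1,\ldots,L_{2n}$ backwards in time from $L_i(T)=y_i$. Weight their law by
\begin{equation}\label{eqn:weight}
\exp\Big(-\alpha\sum_{i=1}^n\big(L_{2i-1}(0)-L_{2i}(0)\big)\Big)\,\mathbf{1}\{L_1>\cdots>L_{2n}>f\text{ on }[0,T]\}
\end{equation}
and normalize. Call the resulting law $Q^\alpha_{T,y,f}$.

The pinned law $Q^\infty_{T,y,f}$ is the weak limit as $\alpha\to\infty$. Equivalently, take $n$ independent pairs in which $(L_{2i-1}+L_{2i})/\sqrt2$ is a backward Brownian motion and $(L_{2i-1}-L_{2i})/\sqrt2$ is an independent three dimensional Bessel bridge vanishing at time $0$. Then condition the pairs to avoid each other and $f$.

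Let $L=(L_1,L_2,\ldots)$ be random continuous functions on $[0,\infty)$ with $L_1(t)>L_2(t)>\cdots$ for $t>0$. Let $\F_{n,T}$ be generated by the values $L_i(t)$ with $i>2n$ or $t\geq T$. For $\alpha\in(-\infty,\infty]$, we call $L$ an \emph{$\alpha$-Gibbs ensemble} if, for all $n$ and $T$, the conditional law of the top $2n$ curves on $[0,T]$ given $\F_{n,T}$ is $Q^\alpha_{T,y,f}$ with $y_i=L_i(T)$ and $f=L_{2n+1}$. This implies the usual Brownian Gibbs property of \cite{CH} on $(0,\infty)$.

The ensemble is \emph{extremal} if the tail field $\mathcal{T}=\bigcap_{n,T}\F_{n,T}$ is trivial. The conditional law of any $\alpha$-Gibbs ensemble given $\mathcal T$ is almost surely extremal and $\alpha$-Gibbs; see \cite[Chapter 7]{Geo}.

\subsection{The half-space Airy line ensembles and their characterization}

The half-space Airy line ensembles $\mathcal A^\alpha$ are constructed in \cite{DY} for finite $\alpha$, starting from the Pfaffian processes of \cite{BBCS}, and in \cite{DSY} for $\alpha=\infty$. We index them by the constant in \eqref{eqn:weight}, which is a fixed multiple of the parameter used there. We need two results from those papers.
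\begin{itemize}
\item[(A1)] The ensemble $\mathcal P^\alpha_i(t)=2^{-1/2}(\mathcal A^\alpha_i(t)-t^2)$ is $\alpha$-Gibbs.
\item[(A2)] As $t\to\infty$, $(\mathcal A^\alpha_i(t))_{i\geq1}$ converges in law to the Airy point process.
\end{itemize}
By Brownian scaling, $\mathcal P^{\alpha,r}(t)=r^{-1}\mathcal P^{\alpha/r}(r^2t)$ is also $\alpha$-Gibbs for each $r>0$.

\begin{thm}\label{thm:main}
Let $\alpha\in(-\infty,\infty]$, and let $L$ be an $\alpha$-Gibbs ensemble such that $L_1(t)/t\to-\infty$ in probability as $t\to\infty$. There are $\mathcal T$-measurable random variables $r>0$ and $X$ such that, conditionally on $\mathcal T$, the ensemble $L$ has the law of $\mathcal P^{\alpha,r}+X$. Each $\mathcal P^{\alpha,r}$ is extremal.
\end{thm}

\begin{cor}\label{cor:strong}
Let $L$ be an $\alpha$-Gibbs ensemble with $L_1(t)/t^2\to-2^{-1/2}$ in probability. Then $L$ has the law of $\mathcal P^\alpha+X$, where $X$ is a random variable independent of $\mathcal P^\alpha$. If also $L_1(t_0)$ has the law of $\mathcal P^\alpha_1(t_0)$ for one $t_0\geq0$, then $L$ has the law of $\mathcal P^\alpha$.
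\end{cor}

\begin{rem}
Theorem \ref{thm:main} rules out top curves that decay like $-t^p$ with $p>1$ and $p\neq2$. We do not treat linear decay. On the whole line, that is the regime of the Airy wanderer ensembles \cite{Dim}.
\end{rem}

\subsection{Drifts, a boundary and linear statistics}

Our use of drifts is in the spirit of Rahman's determinant formula for Brownian last passage percolation with drifts and a boundary \cite{Rah}. There the drifts contribute exponential solutions of the heat equation, an arbitrary boundary enters only through a Brownian hitting time, and the rank of the determinant is the number of drifts. Similar ingredients appear here inside a Gibbs ensemble. The boundary is the unknown curve $L_{2n+1}$, and the drifts are auxiliary parameters. The outcome is a Pfaffian whose size is the number of drifts, whatever the value of $n$. As $n\to\infty$ the hitting terms vanish, which leaves identities for linear statistics of $L$.

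For $\lambda>0$ and $\kappa\in\R$, these statistics are
\[
J(\lambda,\kappa)=\sum_i\int_0^\infty e^{\lambda L_i(t)+\kappa t}\,dt,\qquad J_1(\lambda)=\sum_{i\text{ odd}}e^{\lambda L_i(0)},\qquad J_2(\lambda)=\sum_{i\text{ even}}e^{\lambda L_i(0)}.
\]
Set $D(a)=a^2-\alpha^2$ and $a_*=|\alpha|$ if $\alpha$ is finite. Set $D(a)=2$ and $a_*=0$ if $\alpha=\infty$. Let $w_a=2a/D(a)$. For $a,b\neq\pm\alpha$ with $\lambda=a+b>0$ and $\kappa=(a^2-b^2)/2$, define
\begin{equation}\label{eqn:J}
\J(a,b)=\lambda w_aJ(\lambda,\kappa)-\lambda w_bJ(\lambda,-\kappa)-\frac{2\alpha(a-b)}{D(a)D(b)}\big(J_1(\lambda)-J_2(\lambda)\big).
\end{equation}
When $\alpha=\infty$, the last term and all later terms derived from it are omitted.

Call an extremal $\alpha$-Gibbs ensemble \emph{steep} if $L_1(t)/t\to-\infty$ almost surely.

\begin{thm}\label{thm:formula}
Let $L$ be a steep extremal $\alpha$-Gibbs ensemble. There are $\gamma>0$ and $x_0\in\R$ such that, with $q(a)=\gamma a^3/6+x_0a$,
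\begin{equation}\label{eqn:M}
\E\,\J(a,b)=\frac{a-b}{a+b}\,e^{q(a)+q(b)}\times
\begin{cases}-\dfrac1{(a-\alpha)(b-\alpha)},&\alpha<\infty,\\[2ex] 1/2,&\alpha=\infty.\end{cases}
\end{equation}
Moreover, $L_1(t)/t^2\to-1/(2\gamma)$ almost surely, and the law of $L$ is determined by $(\alpha,\gamma,x_0)$.
\end{thm}

The proof of Theorem \ref{thm:formula} uses neither \cite{AH} nor any property of $\mathcal A^\alpha$. Its algebraic tool is the binary Darboux transformation of the heat equation \cite{MS}, under a constraint of the kind that defines the BKP hierarchy \cite{DJKM}. Darboux transformations have recently been applied to noncolliding paths by Quastel and Rodriguez \cite{QR}, in order to represent solutions of the KP equation. The principle that extremality forces a product formula is familiar from the work of Vershik and Kerov \cite{VK}.

\section{Preliminaries}

Constants $c,C>0$ may change from line to line, and may depend on $\alpha$ and on the law of $L$.

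\subsection{Monotonicity and concentration}

The laws $Q=Q^\alpha_{T,y,f}$ have the following standard properties.
\begin{itemize}
\item[(Q1)] $Q$ is stochastically increasing in $y$ and $f$.
\item[(Q2)] Increasing functions of the paths are positively correlated.
\item[(Q3)] Each $L_i(t)$ has a log-concave law. The increment $Y=L_i(t)-L_i(s)$ satisfies $\E e^{z(Y-\E Y)}\leq e^{z^2|t-s|/2}$ for all $z\in\R$.
\end{itemize}
Indeed, after discretizing time, \eqref{eqn:weight} is the exponential of a linear function times the indicator of a convex set that is closed under pointwise maxima and minima. So (Q1) and (Q2) follow from the FKG inequality, and (Q3) from the Pr\'ekopa and Brascamp--Lieb inequalities \cite{BL}. All three survive weak limits, including $\alpha\to\infty$. They also hold for noncolliding bridges and, when $\alpha$ is finite, for an odd number of paths. Monotonicity for line ensembles comes from \cite{CH}, and concentration by log-concavity from \cite{Wu}.

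Write $m_k(t)=\E L_k(t)$, $S_k=m_1+\cdots+m_k$ and $L_k^*=\sup_tL_k(t)$.

\begin{lem}\label{lem:basic}
An extremal $\alpha$-Gibbs ensemble satisfies (Q2) and (Q3). Each $S_k$ is continuous and concave, and it is nonincreasing if $k$ is even. If $j$ is even, $G\geq0$ and $F\geq0$ is increasing, then
\begin{equation}\label{eqn:dom}
\E\big[G(L_1,\ldots,L_j)\,F(L_{j+1},L_{j+2},\ldots)\big]\leq\E G(L_1,\ldots,L_j)\cdot\E F(L).
\end{equation}
\end{lem}

\begin{proof}
Under $Q$, condition on the top $j$ curves. By (Q2), the remaining curves increase stochastically when the ceiling $L_j$ is removed. By (Q1), they are then dominated by the top $2n-j$ curves of $Q$. So \eqref{eqn:dom} holds for $Q$. By backward martingale convergence, the conditional laws given $\F_{n,n}$ converge to the law of $L$. This transfers \eqref{eqn:dom}, (Q2) and (Q3) to $L$.

Weak convergence of log-concave laws implies convergence of their means, so $S_k$ is continuous. Removing the boundary $L_{k+1}$ lowers the top $k$ curves. Without it, their sum is a Brownian bridge on any interval with prescribed endpoints, which gives concavity. For even $k$ and a free end at time $0$, the sum is a driftless backward Brownian motion, which gives monotonicity.
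\end{proof}

We record some consequences. Let $\zeta_k(t)=L_k(t)-L_k(0)-m_k(t)+m_k(0)$. By (Q3) and chaining,
\begin{equation}\label{eqn:chain}
\Pr\Big(\sup_t\,(\zeta_k(t)-At)>x\Big)\leq Ce^{-cAx}\qquad(A,x\geq1)
\end{equation}
uniformly in $k$, and likewise for $-\zeta_k$. Thus $L_1(t)-m_1(t)=o(t)$ almost surely. Since $m_1$ is concave, $L_1(t)/t$ has a deterministic limit in $[-\infty,\infty)$. A log-concave variable is at most its mean with probability at least $1/e$, so
\begin{equation}\label{eqn:quarter}
\Pr\big(L_k(t)\leq m_k(t)+C+t\text{ for all }t\big)\geq1/4.
\end{equation}
Finally, \eqref{eqn:dom} gives
\begin{equation}\label{eqn:sub}
\Pr(L^*_{j+i}>x)\leq\Pr(L^*_j>x)\,\Pr(L^*_i>x)\qquad(j\text{ even}).
\end{equation}

\subsection{Bounds for steep ensembles}

\begin{lem}\label{lem:steep}
Let $L$ be extremal and steep.
\begin{itemize}
\item[(i)] For every $A$, the variable $\sup_t(L_1(t)+At)$ has all positive exponential moments.
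\item[(ii)] $\Pr(L_k^*>-ck^{1/3})\leq Ce^{-ck^{1/3}}$.
\item[(iii)] For each $T$, almost surely for all large $k$, the $\frac13$-H\"older seminorm of $L_k$ on $[0,T]$ is at most $k^2$.
\end{itemize}
\end{lem}

\begin{proof}
(i) By \eqref{eqn:chain} and steepness, it suffices to treat $L_1(0)$. Log-concavity and \eqref{eqn:chain} give $\Pr(L_1^*>x)\leq Ce^{-cx}$. Fix an even $k$ and a small $\eta$, and let $T=\eta x$. For large $x$ we have $\Pr(L^*_{k+1}>x/2)\leq e^{-ckx}$ by \eqref{eqn:sub}, and $\Pr(L_1(T)>0)\leq Ce^{-c|m_1(T)|}\leq e^{-kx}$.

Outside these two events, the top $k$ curves are dominated by the law $Q$ with boundary $x/2$ and endpoints $x/2+iKT$, $1\leq i\leq k$. For a large constant $K$, the conditioning in this law has probability tending to one, and the mean of $L_1(0)$ is at most $x/2+C_kT$. If $\eta\leq1/(4C_k)$, then (Q3) gives $Q(L_1(0)>x)\leq e^{-cx/\eta}$. Since $k$ and $1/\eta$ can be arbitrarily large, (i) follows.

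Before turning to (ii) and (iii), we show that for fixed $\epsilon>0$ and $T\geq2$, and all large $k$,
\begin{equation}\label{eqn:tk}
\text{there is }t_k\geq T\text{ with }m_{k+1}(t_k)\geq-\epsilon\sqrt k\,t_k.
\end{equation}
Suppose not, and put $A=\epsilon\sqrt k/2$. By \eqref{eqn:quarter}, with probability at least $1/4$ we have $L_{k+1}(t)\leq-At$ for all $t\geq T$. Fix $T_0$, and choose $K>0$ so that the events $L_1(T)>K$ and $L_1(T+T_0)<-K$ each have probability at most $0.01$. Choose $\tau>T+T_0$ with $\Pr(L_1(\tau)>-A\tau)\leq0.01$.

With probability at least $0.23$, the boundary data of the top $k$ curves on $[T,\tau]$ lie below the line $K-A(t-T)$. These curves are then dominated by $k$ noncolliding Brownian excursions above that line. At a fixed time the squared heights of the excursions form a scaled Laguerre ensemble \cite{TW}. In particular, the top height at time $T+T_0$ has median at most $C\sqrt{kT_0}$, uniformly in $\tau$. Hence
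\[
\Pr\big(L_1(T+T_0)\leq K-AT_0+C\sqrt{kT_0}\big)\geq0.1.
\]
If $T_0$ is large in terms of $\epsilon$, this contradicts the choice of $K$ for large $k$. This proves \eqref{eqn:tk}.

(ii) Compare the top $k$ curves on $[s,t_k]$ with $k$ noncolliding bridges from $L_k(s)$ to $L_k(t_k)$, and let $s\downarrow0$. For an absolute constant $c_0>0$ we get
\[
m_1(1)\geq(1-1/t_k)\,m_k(0)+m_k(t_k)/t_k+c_0\sqrt k.
\]
With $\epsilon=c_0/2$, this gives $m_k(0)\leq-c\sqrt k$ for large $k$. So for large even $k$ we have $m_k(t)\leq S_k(0)/k\leq-c\sqrt k$ for all $t$. Also $m_k(t)\leq m_1(t)\leq C-2t$. Averaging these two bounds and using \eqref{eqn:quarter}, we find $\Pr(L_k^*>-c\sqrt k)\leq3/4$. By \eqref{eqn:sub}, $\Pr(L^*_{jk}>-c\sqrt k)\leq(3/4)^j$. Take $j=\lfloor\sqrt k\rfloor$.

(iii) By (Q3), chaining and the Borel--Cantelli lemma, the seminorm of $\zeta_k$ is eventually at most $k$. It remains to bound the seminorm of the concave function $\varphi=S_j-S_j(0)$ for $j\leq k$. Take $t_k\geq T+2$ in \eqref{eqn:tk}. Then $\varphi(t_k)\geq-Ck^{3/2}t_k$, so $\varphi(T+1)\geq-C_Tk^{3/2}$.

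In the other direction, we claim that $\varphi(t)\leq C\sqrt k\,(t+\sqrt t)$ on $[0,T+1]$. For even $j$ we have $\varphi\leq0$. For odd $j$ and finite $\alpha$, the argument of Lemma \ref{lem:basic} gives $\varphi(t)\leq|\alpha|t$. For odd $j$ and $\alpha=\infty$, the identity $2S_j=S_{j-1}+S_{j+1}+m_j-m_{j+1}$ gives $2\varphi\leq m_j-m_{j+1}$. Condition on the other curves, on $L_j+L_{j+1}$ and on all values at time $t_k$. The gap $L_j-L_{j+1}$ is then a multiple of a Bessel bridge conditioned to stay below a barrier, so it is dominated by the unconditioned bridge. Hence
\[
m_j(t)-m_{j+1}(t)\leq\frac t{t_k}\big(m_1(t_k)-m_{k+1}(t_k)\big)+C\sqrt t,
\]
and the claim follows. By concavity, whenever $t+h\leq T$,
\[
h\big(\varphi(T+1)-\varphi(T)\big)\leq\varphi(t+h)-\varphi(t)\leq\varphi(h).
\]
So the seminorm of $\varphi$ is at most $C_Tk^{3/2}$.
\end{proof}

Parts (i) and (ii), together with H\"older's inequality, show that for all $\lambda>0$ and $A$,
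\begin{equation}\label{eqn:Z}
Z_{\lambda,A}=\sum_ii\,\sup_te^{\lambda L_i(t)+At}\quad\text{has finite moments of all orders.}
\end{equation}
Thus the mixed moments of $J$, $J_1$ and $J_2$ are finite, and they are analytic in the parameters on $\{\Re\lambda>0,\ \kappa\in\mathbb C\}$.

\section{Noncolliding paths with drifts and boundary}

We now derive a Pfaffian formula for $Q^\alpha_{T,y,f}$ when $f$ is Lipschitz, with constant $\Lambda\geq1$. Let $p(s,x;t,z)$ be the transition density of Brownian motion killed on $f$. For a drift $a>a_*$, put
\[
u_a^0(t,x)=e^{ax-a^2t/2},\qquad v_a^0(t,x)=w_ae^{ax+a^2t/2}.
\]
Let $W$ be a Brownian motion with $W(t)=x$. Let $\tau$ be the first time that it meets the graph of $f$ or the half-line $\{T\}\times(-\infty,y_1]$. For $x>f(t)$, define
\begin{equation}\label{eqn:u}
u_a(t,x)=u_a^0(t,x)-\E\big[u_a^0(\tau,W(\tau));\,\tau\leq T\big]=\int_{y_1}^\infty p(t,x;T,z)\,u_a^0(T,z)\,dz.
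\end{equation}
Define also $v_a(t,x)=\int v_a(0,z)\,p(0,z;t,x)\,dz$, where
\begin{equation}\label{eqn:v}
v_a(0,x)=\begin{cases}2\int_{-\infty}^x\cosh(\alpha(x-z))\,u_a(0,z)\,dz,&\alpha<\infty,\\ \partial_xu_a(0,x),&\alpha=\infty.\end{cases}
\end{equation}
Both functions are set to zero below $f$. Above $f$, $u_a$ solves the backward heat equation and $v_a$ solves the forward one. Note that the rule \eqref{eqn:v} sends $u_a^0$ to $v_a^0$.

Let $\omega(t)=1+t^{-1/2}+(T-t)^{-1/2}$. We use the standard gradient estimate for a solution $h$ of either equation that vanishes on $f$. It bounds $|\partial_xh(t,x)|$ by $C\Lambda\,\omega(t)$ times the supremum of $|h|$ over a unit neighbourhood of $(t,x)$. When $x\geq\max f+1$, neither the boundary condition nor the factor $\Lambda$ is needed.

Fix drifts $a_1,\ldots,a_{2k}>a_*$, and let $u=(u_{a_p})$ and $v=(v_{a_p})$ be column vectors. Let $\Theta$ be the antisymmetric matrix whose only nonzero entries above the diagonal are $\Theta_{2j-1,2j}=\theta_j$. We work with formal power series in $\theta_1,\ldots,\theta_k$. Set
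\begin{equation}\label{eqn:V}
\Omega=\int_{-\infty}^xuv^\tr,\qquad\Gamma=(I+\Theta\Omega)^{-1}\Theta,\qquad\sigma=v^\tr\Gamma u,\qquad V=\partial_x\sigma=\partial_x^2\log\det(I+\Theta\Omega).
\end{equation}
For finite $\alpha$, let $g_1(x)=e^{-\alpha x}$ and $g_2(x)=e^{\alpha x}$. At time $0$, define
\begin{equation}\label{eqn:g}
G_j=\int_{-\infty}^xg_ju,\qquad\hat g_j=g_j-v^\tr\Gamma G_j,\qquad V_j=\log(\hat g_j/g_j)\qquad(j=1,2).
\end{equation}
For $\alpha=\infty$, let $V_1=V_2=0$. Finally, put
\begin{equation}\label{eqn:H}
H=\sum_{i=1}^{2n}\int_0^TV(t,L_i(t))\,dt+\sum_{i=1}^n\Big(V_1(L_{2i-1}(0))+V_2(L_{2i}(0))\Big).
\end{equation}

\begin{thm}\label{thm:finite}
There is an antisymmetric function $M_{T,y,f}(a,b)$ such that, for all $k$ and all drifts, the coefficient of $\theta_1\cdots\theta_k$ in $\E e^H$ under $Q^\alpha_{T,y,f}$ equals
\[
\Pf\big[M_{T,y,f}(a_p,a_q)\big]_{p,q=1}^{2k}.
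\]
\end{thm}

\subsection{Proof of Theorem \ref{thm:finite}}

Let $\psi_i(t,x)=p(t,x;T,y_i)$. For $\psi=\psi_i$, define
\[
B_\psi=\int_x^\infty v\psi,\qquad C_\psi=\Gamma^\tr B_\psi,\qquad\hat\psi=\psi+C_\psi\cdot u.
\]
On the boundary $f$ we have $\Gamma=\Theta$ and $B_{\psi_i}=v(T,y_i)$.

\begin{lem}\label{lem:darboux}
The function $\hat\psi_i$ is the Feynman--Kac kernel from $(t,x)$ to $(T,y_i)$ of Brownian motion killed on $f$ and weighted by $\exp\int V$.
\end{lem}

\begin{proof}
Let $\mathcal H=\partial_t+\frac12\partial_x^2$. The heat equations give $\partial_t\Omega=\frac12(uv_x^\tr-u_xv^\tr)$ and $\mathcal HB_\psi=-v_x\psi$. Since $d\Gamma=-\Gamma(d\Omega)\Gamma$, we find that
\[
\Gamma_x=-\Gamma uv^\tr\Gamma,\qquad\mathcal H\Gamma=-\Gamma uv_x^\tr\Gamma+\sigma\,\Gamma uv^\tr\Gamma.
\]
Hence $\mathcal H(\Gamma u)=-(v_x^\tr\Gamma u-\sigma^2+v^\tr\Gamma u_x)\,\Gamma u=-V\,\Gamma u$, and
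\[
\mathcal H\hat\psi=-VB_\psi^\tr\Gamma u-\psi\,v_x^\tr\Gamma u-\psi\,v^\tr(\Gamma u)_x=-V\hat\psi.
\]
The coefficients of $\hat\psi_i-\psi_i$ are bounded, vanish on $f$ and have Gaussian decay as $x\to\infty$. They tend to zero as $t\uparrow T$ for $x\neq y_i$, because $B_{\psi_i}\to0$ above $y_i$ and $u\to0$ below $y_1$. The coefficients of $V$ are $O(\omega(t)(1+e^{Cx}))$. The lemma follows from Duhamel's formula, order by order in $\theta$.
\end{proof}

The interaction at the origin is described by a skew form on functions at time $0$:
\[
[\psi,\phi]_g=\iint_{x>z}g_1(x)g_2(z)\big(\psi(x)\phi(z)-\phi(x)\psi(z)\big)\,dx\,dz.
\]
For $\alpha=\infty$ we use $[\psi,\phi]=\int\psi\,\partial_x\phi$ instead, and ignore the subscripts $g$ and $\hat g$. The choice \eqref{eqn:v} was made for the sake of the next lemma.

\begin{lem}\label{lem:skew}
$[\hat\psi_i,\hat\psi_j]_{\hat g}=[\psi_i,\psi_j]_g-v(T,y_i)^\tr\,\Theta\,v(T,y_j)$.
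\end{lem}

\begin{proof}
Write $\psi=\psi_i$, $\phi=\psi_j$ and $\partial=\partial_x$. We have $\partial C_\psi=-\hat\psi\,\Gamma^\tr v$. Since $\Gamma^{-1}=\Theta^{-1}+\Omega$ with $\Theta^{-1}$ antisymmetric, we also have $\Gamma+\Gamma^\tr=\Gamma(\Omega+\Omega^\tr)\Gamma^\tr$. Therefore
\begin{equation}\label{eqn:prim}
\partial(B_\psi^\tr\Gamma B_\phi)=\hat\psi\,\big(v\cdot C_\phi-v^\tr\Gamma(\Omega+\Omega^\tr)C_\phi\big)-\phi\;v\cdot C_\psi.
\end{equation}
The integral of the left side over $x>f(0)$ is $-v(T,y_i)^\tr\Theta v(T,y_j)$. We compute the integral of the right side.

Suppose $\alpha=\infty$. Then $v=\partial u$ and $\Omega+\Omega^\tr=uu^\tr$. Put $\chi_\psi=C_\psi\cdot u=\hat\psi-\psi$, so that $v\cdot C_\psi=\partial\chi_\psi+\sigma\hat\psi$. The right side of \eqref{eqn:prim} becomes
\[
\hat\psi\,\partial\chi_\phi-\phi\,\partial\chi_\psi=\hat\psi\,\partial\hat\phi-\psi\,\partial\phi-\partial(\phi\chi_\psi),
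\]
whose integral is $[\hat\psi,\hat\phi]-[\psi,\phi]$.

Suppose $\alpha$ is finite. Then $v=g_2G_1+g_1G_2$ and $\Omega+\Omega^\tr=G_1G_2^\tr+G_2G_1^\tr$. For $l=1,2$, let $P_l^\psi=\int_x^\infty g_l\psi$ and $\hat P_l^\psi=\int_x^\infty\hat g_l\hat\psi$. Differentiation shows that $C_\psi\cdot G_l=P_l^\psi-\hat P_l^\psi$. In particular, $P_l^\psi$ and $\hat P_l^\psi$ take a common value $p_l^\psi$ at $f(0)$. The right side of \eqref{eqn:prim} becomes
\begin{multline*}
\Big(\hat\psi\,(\hat g_1P_2^\phi+\hat g_2P_1^\phi)+\phi\,(g_2\hat P_1^\psi+g_1\hat P_2^\psi)\Big)\\
-\phi\,(g_2P_1^\psi+g_1P_2^\psi)-\hat\psi\,(\hat g_2\hat P_1^\phi+\hat g_1\hat P_2^\phi).
\end{multline*}
The first line is $-\partial(\hat P_1^\psi P_2^\phi+\hat P_2^\psi P_1^\phi)$, with integral $p_1^\psi p_2^\phi+p_2^\psi p_1^\phi$. The two subtracted terms have integrals $[\psi,\phi]_g+p_2^\psi p_1^\phi$ and $[\hat\phi,\hat\psi]_{\hat g}+p_1^\psi p_2^\phi$. The total is $[\hat\psi,\hat\phi]_{\hat g}-[\psi,\phi]_g$.
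\end{proof}

We can now prove the theorem. For $x_1>\cdots>x_{2n}$, the Pfaffian of the antisymmetric matrix with entries $g_1(x_i)g_2(x_j)$ for $i<j$ is $\prod_ig_1(x_{2i-1})g_2(x_{2i})$. The same holds with $\hat g$ in place of $g$. So for finite $\alpha$, Lemma \ref{lem:darboux} and the formulas of Karlin--McGregor \cite{KM} and de Bruijn \cite{dB} give
\[
\E e^H=\frac{\Pf\big([\hat\psi_i,\hat\psi_j]_{\hat g}\big)}{\Pf\big([\psi_i,\psi_j]_g\big)}.
\]
This also holds for $\alpha=\infty$. To see this, keep $V$ fixed, apply the same formulas under $Q^{\alpha'}$ without changing $g$, and let $\alpha'\to\infty$. The skew form multiplied by $\alpha'^2$ tends to $-2\int\psi\,\partial\phi$, and (Q3) gives uniform integrability.

Let $A=([\psi_i,\psi_j]_g)_{i,j}$ and define
\[
M_{T,y,f}(a,b)=\sum_{i,j}v_a(T,y_i)\,(A^{-1})_{ij}\,v_b(T,y_j).
\]
Let $\mathsf M=(M_{T,y,f}(a_p,a_q))_{p,q}$. Lemma \ref{lem:skew} gives $(\E e^H)^2=\det(I-\Theta\mathsf M)$. The square root of this determinant with constant term $1$ is $\sum_S\theta_S\Pf\mathsf M_S$. Here $S\subset\{1,\ldots,k\}$, $\theta_S=\prod_{j\in S}\theta_j$, and $\mathsf M_S$ retains the indices $2j-1$ and $2j$ for $j\in S$. This proves Theorem \ref{thm:finite}.

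\subsection{Limit transition to the infinite ensemble}

Define $H^0$ by \eqref{eqn:V}--\eqref{eqn:H} with $u^0,v^0$ in place of $u,v$, summing over all curves and integrating over $[0,\infty)$. Let $\J_S$ be the coefficient of $\theta_S$ in $H^0$. It is a finite linear combination of the statistics $J$, $J_1$ and $J_2$, with coefficients rational in the drifts. In this case
\begin{equation}\label{eqn:free}
\Omega_{pq}=\frac{u^0_{a_p}v^0_{a_q}}{a_p+a_q},\qquad\frac{(G_1)_p}{g_1}=\frac{u^0_{a_p}}{a_p-\alpha},\qquad\frac{(G_2)_p}{g_2}=\frac{u^0_{a_p}}{a_p+\alpha}.
\end{equation}
Expanding to first order gives $\J_{\{j\}}=\J(a_{2j-1},a_{2j})$, the statistic \eqref{eqn:J}.

\begin{prop}\label{prop:moments}
Let $L$ be extremal and steep, and let $M(a,b)=\E\J(a,b)$. For all $a_1,\ldots,a_{2k}>a_*$,
\begin{equation}\label{eqn:moments}
\sum_\pi\E\prod_{S\in\pi}\J_S=\Pf\big[M(a_p,a_q)\big]_{p,q=1}^{2k},
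\end{equation}
where $\pi$ runs over the partitions of $\{1,\ldots,k\}$.
\end{prop}

\begin{proof}
Choose $\epsilon>0$ with $a_p>a_*+2\epsilon$ for all $p$. Let $T\geq1$ be so large that $y_1=L_1(T)\leq0$. By Lemma \ref{lem:steep}, for all large $n$ there is a piecewise linear $f$ on $[0,T]$ with
\[
L_{2n+1}-1/n\leq f\leq L_{2n+1},\qquad\Lambda\leq n^C,\qquad\max f\leq-R:=-cn^{1/3}.
\]
We claim that for $n$ large in terms of $T$ and $y_1$, and for each $a=a_p$,
\begin{equation}\label{eqn:error}
|\partial_x^j(u_a-u_a^0)|+|\partial_x^j(v_a-v_a^0)|\leq Ce^{\epsilon y_1}\,\omega(t)^j\,e^{(a-\epsilon)x+Ct}.
\end{equation}
This is to hold everywhere for $j=0$ and above $f$ for $j=1$, with $C$ independent of $n$ and $T$.

At the hitting time in \eqref{eqn:u} we have $W(\tau)\leq y_1$, and so $u_a^0\leq e^{\epsilon y_1}u^0_{a-\epsilon}$ there. Optional stopping gives the bound on $u_a-u_a^0$. Its derivative is bounded by the interior gradient estimate when $x\geq1-R$. For smaller $x$, both $\partial_xu_a$ and $\partial_xu_a^0$ are at most $n^C\omega(t)e^{ax}$ in absolute value. This suffices, because $n^Ce^{-\epsilon R}\to0$.

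By \eqref{eqn:v}, the bound on $v_a-v_a^0$ now holds at time $0$, and $|v_a|\leq n^Ce^{ax+CT}$ everywhere. On the graph of $f$ we have $v_a^0\leq Ce^{CT-\epsilon R}e^{(a-\epsilon)x}$. Optional stopping and the same two gradient estimates complete the proof of \eqref{eqn:error}.

Each coefficient of $V$, $V_1$ or $V_2$ is a polynomial in $u$, $v$, $\Omega$, $G_j/g_j$ and at most one first derivative of $u$ or $v$. So \eqref{eqn:error} shows that replacing $u,v$ by $u^0,v^0$ changes each coefficient of $H$ by at most
\begin{equation}\label{eqn:error2}
Ce^{\epsilon y_1}\,(Z_{\epsilon,C}+Z_{C,C}),
\end{equation}
where the sums \eqref{eqn:Z} are restricted to $i\leq2n$ and $t\leq T$.

By (Q1), the conditional law of $L$ given $\F_{n,T}$ lies stochastically between $Q^\alpha_{T,y,f}$ and its upward shift by $1/n$. Hence the moments of \eqref{eqn:error2} under $Q^\alpha_{T,y,f}$ are bounded by conditional moments under $L$. Products of the truncated statistics $J,J_1,J_2$ are increasing, and the shift multiplies them by $1+O(1/n)$. So their expectations under the two laws agree up to that factor.

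Now let $T\to\infty$, with $n=n(T)$ growing fast enough. Then $y_1\to-\infty$. By \eqref{eqn:Z} and tail triviality, along a subsequence all the conditional expectations above converge almost surely to unconditional ones. The case $k=1$ of Theorem \ref{thm:finite} gives $M_{T,y,f}(a_p,a_q)\to M(a_p,a_q)$. The general case then gives \eqref{eqn:moments}.
\end{proof}

\section{Proof of Theorem \ref{thm:formula}}

Throughout this section, $L$ is extremal and steep, and $M(a,b)=\E\J(a,b)$.

\subsection{A quadratic relation}

\begin{lem}\label{lem:cov}
Fix $a\neq\pm\alpha$ and $b,b'>a_*$. Then $\Cov(\J(a,\lambda-a),\J(b,b'))\to0$ as $\lambda\downarrow0$.
\end{lem}

\begin{proof}
The variable $Y=\J(b,b')$ is a finite linear combination of sums $\sum_iY_i$, in which $Y_i\geq0$ is an increasing function of $L_i$ and $\sum_iiY_i$ is square integrable. Apply (Q2), and apply \eqref{eqn:dom} with the even index $j\in\{i,i+1\}$. For real $\beta$ this gives
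\[
0\leq\Cov\big(\lambda J(\lambda,\lambda\beta),Y_i\big)\leq(i+1)\,\E\Big[Y_i\cdot\lambda\int_0^\infty e^{\lambda(L_1(t)+\beta t)}\,dt\Big].
\]
For every $A>\beta$, the second factor inside the expectation is at most $(A-\beta)^{-1}e^{\lambda\sup_t(L_1(t)+At)}$. So it tends to zero in mean square as $\lambda\downarrow0$, uniformly for bounded $\beta$. Summing over $i$ deals with the first two terms of \eqref{eqn:J}.

For the last term, write $J_1(\lambda)-J_2(\lambda)=\sum_i(-1)^{i-1}e^{\lambda L_i(0)}$. The sum of the first $2n$ terms tends to zero in mean square. The remainder is $\F_{n,n}$-measurable and lies in $[0,e^{\lambda L_1(0)}]$. Its covariance with $Y$ is therefore at most $C\|\E[Y\mid\F_{n,n}]-\E Y\|_2$ in absolute value. This tends to zero as $n\to\infty$.
\end{proof}

\begin{lem}\label{lem:relation}
For real $a\neq\pm\alpha$ and $b,b'>\max(|a|,a_*)$,
\begin{equation}\label{eqn:relation}
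\frac{2w_a(bb'-a^2)(b+b')}{(b^2-a^2)(b'^2-a^2)}\,M(b,b')=M(a,b)M(-a,b')-M(a,b')M(-a,b).
\end{equation}
\end{lem}

\begin{proof}
For $k=2$, the identity \eqref{eqn:moments} reads
\begin{equation}\label{eqn:two}
\Cov(\J_{\{1\}},\J_{\{2\}})+\E\J_{\{1,2\}}=M(a_1,a_4)M(a_2,a_3)-M(a_1,a_3)M(a_2,a_4).
\end{equation}
It continues meromorphically to the convex domain where $\Re(a_p+a_q)>0$ for all $p\neq q$. We take $(a_1,\ldots,a_4)=(a,\lambda-a,b,b')$ and let $\lambda\downarrow0$. The covariance disappears by Lemma \ref{lem:cov}. It remains to evaluate $\J_{\{1,2\}}$ at $\lambda=0$.

The coefficient of $\theta_1\theta_2$ in $\log\det(I+\Theta\Omega)$ is
\begin{equation}\label{eqn:trace}
-\sum\varepsilon_{pq}\varepsilon_{rs}\,\Omega_{qr}\Omega_{sp},
\end{equation}
summed over $\{p,q\}=\{1,2\}$ and $\{r,s\}=\{3,4\}$, with $\varepsilon_{pq}=\operatorname{sgn}(q-p)$. At $\lambda=0$ we have $a_q=-a_p$. By \eqref{eqn:free} and $w_{-a}=-w_a$, the sum \eqref{eqn:trace} equals $-K\sum\varepsilon_{rs}v^0_{a_r}u^0_{a_s}$, where
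\[
K=\frac{w_a}{(b-a)(b'+a)}+\frac{w_a}{(b+a)(b'-a)}=\frac{2w_a(bb'-a^2)}{(b^2-a^2)(b'^2-a^2)}.
\]
So the coefficient of $\theta_1\theta_2$ in $V$ is $-(b+b')K$ times the coefficient of $\theta_2$.

The same holds for $V_1$. Indeed, $\hat g_1/g_1=\det(I+\Theta\tilde\Omega)/\det(I+\Theta\Omega)$, where
\[
\tilde\Omega_{pq}=\Omega_{pq}-\frac{(G_1)_p\,v^0_{a_q}}{g_1}=-\frac{a_q+\alpha}{a_p-\alpha}\,\Omega_{pq}.
\]
Hence the coefficient of $\theta_1\theta_2$ in $V_1$ is \eqref{eqn:trace} with each summand multiplied by
\[
\frac{(a_r+\alpha)(a_p+\alpha)}{(a_q-\alpha)(a_s-\alpha)}-1=-\frac{b+b'}{a_s-\alpha}.
\]
The coefficient of $\theta_2$ in $V_1$ is $-\sum\varepsilon_{rs}v^0_{a_r}u^0_{a_s}/(a_s-\alpha)$, which confirms the claim. For $V_2$, change the sign of $\alpha$.

Thus $\J_{\{1,2\}}=-(b+b')K\,\J(b,b')$ at $\lambda=0$, and \eqref{eqn:two} becomes \eqref{eqn:relation}.
\end{proof}

\subsection{The product form}

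\begin{prop}\label{prop:product}
The formula \eqref{eqn:M} holds for some odd entire function $q$ that is real on $\R$.
\end{prop}

\begin{proof}
The function $Y(b,b')=(b+b')D(b)D(b')M(b,b')$ is antisymmetric and analytic on $\Re(b+b')>0$. It is not identically zero, because the first term of \eqref{eqn:J} dominates as $\kappa\to\infty$ with $\lambda$ fixed.

Restrict $b,b'$ to the interval $(a_*+1,\infty)$. By \eqref{eqn:relation}, the kernel $(bb'-z)Y(b,b')$ has rank at most two for infinitely many $z=a^2$. Its $4\times4$ Pfaffians are polynomials in $z$, so they vanish identically. The coefficient of $z^2$ shows that $Y=F_1\wedge F_2$ for two linearly independent analytic functions. The coefficient of $z$ shows that $F_1,F_2,bF_1,bF_2$ are linearly dependent. So the span of $F_1,F_2$ contains a nonzero function $F$ together with $bF$, and these two form a basis of it. After multiplying $F$ by a complex constant,
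\begin{equation}\label{eqn:rankone}
Y(b,b')=(b-b')F(b)F(b').
\end{equation}
By fixing a large $b'$ with $F(b')\neq0$, we extend $F$ to an entire function. Then \eqref{eqn:rankone} holds on all of $\Re(b+b')>0$.

Substitute \eqref{eqn:rankone} into \eqref{eqn:relation} and use the identity
\[
(b-a)^2(b'+a)^2-(b+a)^2(b'-a)^2=4a(b-b')(bb'-a^2).
\]
The result is $F(a)F(-a)=D(a)$. If $\alpha=\infty$, it follows that $F=\pm\sqrt2\,e^q$ with $q$ odd and entire.

If $\alpha$ is finite, then $F$ has exactly one zero, which is simple and lies at $\alpha$ or $-\alpha$. When $\alpha\neq0$, formula \eqref{eqn:J} gives, for $a>|\alpha|$ and $\lambda=a+\alpha$,
\[
Y(a,\alpha)=-2\alpha\lambda(a-\alpha)\,\E\big[\lambda^2J(\lambda,-\kappa)+J_1(\lambda)-J_2(\lambda)\big].
\]
This is nonzero since $J_1\geq J_2$. So the zero of $F$ is at $-\alpha$, and $F(a)=\pm\mathbf i\,(a+\alpha)e^{q(a)}$ with $q$ odd and entire.

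In both cases we obtain \eqref{eqn:M}. The function $q$ is real on $\R$ because $M$ is real and $q(0)=0$.
\end{proof}

\subsection{The exponent is cubic}

Let $\rho_\lambda(t)=\E\sum_ie^{\lambda L_i(t)}$, and define the measure $\nu_\lambda(ds)=\rho_\lambda(s/\lambda)\,ds$ on $(0,\infty)$. Fix $\beta>a_*$, and put $a=\lambda/2+\beta$ and $b=\lambda/2-\beta$, so that $\kappa=\lambda\beta$. Taking expectations in \eqref{eqn:J} gives
\begin{equation}\label{eqn:laplace}
\int\big(w_{\beta+\lambda/2}\,e^{\beta s}+w_{\beta-\lambda/2}\,e^{-\beta s}\big)\,\nu_\lambda(ds)=M(a,b)+\frac{4\alpha\beta\,\delta_\lambda}{D(a)D(b)},
\end{equation}
where $\delta_\lambda=\E[J_1(\lambda)-J_2(\lambda)]$ stays bounded as $\lambda\downarrow0$. By Proposition \ref{prop:product},
\[
M(a,b)=w_\beta\Big(\frac1\lambda+q'(\beta)-\frac{\alpha}{\beta^2-\alpha^2}+O(\lambda)\Big).
\]
Here and below, the terms containing $\alpha$ are absent when $\alpha=\infty$.

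The integrand in \eqref{eqn:laplace} is $(2w_\beta+O(\lambda^2))\cosh\beta s+O(\lambda)\sinh\beta s$. To leading order we get $2\lambda\int\cosh(\beta s)\,\nu_\lambda(ds)\to1$ for every $\beta>a_*$. So $2\lambda\nu_\lambda$ concentrates at $0$ together with all its exponential moments, and $\lambda\int\sinh(\beta s)\,\nu_\lambda(ds)\to0$. To the next order,
\begin{equation}\label{eqn:levy}
2\int\cosh(\beta s)\,\nu_\lambda(ds)=\frac1\lambda+q'(\beta)+\frac{\alpha(2\delta_\lambda-1)}{\beta^2-\alpha^2}+o(1).
\end{equation}
Subtracting \eqref{eqn:levy} at two values of $\beta$ shows that $\int s^2e^{As}\,\nu_\lambda(ds)$ stays bounded for every $A$.

Steepness forces this mass to move to the origin. For $i>2$ we have $e^{\lambda L_i}\leq e^{\lambda L_1/2}e^{\lambda L_i/2}$, so \eqref{eqn:dom} with $j=2$ gives
\[
\rho_\lambda(t)\leq2\,\E e^{\lambda L_1(t)}+\E e^{\lambda L_1(t)/2}\cdot\rho_{\lambda/2}(t).
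\]
Put $t=s/\lambda$. By Lemma \ref{lem:steep}(i), both expectations tend to zero uniformly for $s$ in compact subsets of $(0,\infty)$. Since $\nu_{\lambda/2}$ is bounded on such sets, $\nu_\lambda$ tends to zero on them.

Pass to a subsequence along which $\delta_\lambda$ converges and $2\int s^2\,\nu_\lambda(ds)\to\gamma$. Then $2\int(\cosh\beta s-1)\,\nu_\lambda(ds)\to\gamma\beta^2/2$. By \eqref{eqn:levy}, there are constants $x_0$ and $x_1$, with $x_1=0$ if $\alpha=\infty$, such that
\[
q'(\beta)=\frac{\gamma\beta^2}2+x_0+\frac{x_1}{\beta^2-\alpha^2}\qquad(\beta>a_*).
\]
Since $q$ is entire, $x_1=0$. Thus $q(a)=\gamma a^3/6+x_0a$.

Now take $\lambda=1$ and $\beta\to\infty$ in \eqref{eqn:laplace}. The quantity $\E J(1,\beta)$ grows faster than every exponential. So $\gamma>0$ and $\log\E J(1,\beta)\sim\gamma\beta^2/2$. For each $\epsilon\in(0,1)$,
\[
e^{m_1(t)}\leq\rho_1(t)\leq\E\big[e^{(1-\epsilon)L_1(t)}Z_{\epsilon,0}\big]\leq C_\epsilon\,e^{(1-\epsilon)m_1(t)+Ct},
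\]
by Jensen's and H\"older's inequalities, (Q3) and Lemma \ref{lem:steep}. Hence $\sup_t(m_1(t)+\beta t)\sim\gamma\beta^2/2$. Since $m_1$ is concave, $m_1(t)\sim-t^2/(2\gamma)$. By \eqref{eqn:chain}, $L_1(t)/t^2\to-1/(2\gamma)$ almost surely.

\subsection{Uniqueness}

Let $L$ and $\tilde L$ be steep extremal ensembles with the same $(\alpha,\gamma,x_0)$, and hence the same $M$. Write $\Delta(Y)=\E Y(L)-\E Y(\tilde L)$. Let $\mathcal V$ be the linear span of all the statistics $J(\lambda,\kappa)$ and $J_1(\lambda)+J_2(\lambda)$, together with $J_1(\lambda)-J_2(\lambda)$ if $\alpha\notin\{0,\infty\}$. Every $\J_S$ lies in $\mathcal V$, because $V_1=V_2$ when $\alpha\in\{0,\infty\}$.

\begin{lem}\label{lem:separate}
Let $Y$ be a product of elements of $\mathcal V$. If $\Delta(Y\J(a,b))=0$ for all $a,b>a_*$, then $\Delta(YY')=0$ for all $Y'\in\mathcal V$.
\end{lem}

\begin{proof}
By analyticity, the hypothesis extends to $a=\lambda/2+\beta$ and $b=\lambda/2-\beta$ for all $\lambda>0$ and complex $\beta$. Fix $\lambda$. The function $h(\kappa)=\Delta(YJ(\lambda,\kappa))$ is entire and bounded on $\Re\kappa\leq0$, and it tends to zero as $\kappa\to-\infty$. By \eqref{eqn:J},
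\[
h(\lambda\beta)=\frac{w_b}{w_a}\,h(-\lambda\beta)+\frac{2\alpha\beta}{\lambda aD(b)}\,\Delta\big(Y(J_1(\lambda)-J_2(\lambda))\big).
\]
Both coefficients are bounded as $|\beta|\to\infty$, so $h$ is bounded on $\Re\kappa\geq0$ as well. Liouville's theorem gives $h=0$. The last term must then vanish, which settles $Y'=J_1(\lambda)-J_2(\lambda)$ for $\alpha\notin\{0,\infty\}$.

Finally, $h$ is the Laplace transform of the continuous function $t\mapsto\Delta(Y\sum_ie^{\lambda L_i(t)})$. So this function vanishes, and its value at $t=0$ settles $Y'=J_1(\lambda)+J_2(\lambda)$.
\end{proof}

We show by induction on $k$ that $\Delta$ vanishes on products of $k$ elements of $\mathcal V$. The right side of \eqref{eqn:moments} is the same for both ensembles. By the induction hypothesis, so are all terms on the left with fewer than $k$ factors. Hence $\Delta(\prod_{j=1}^k\J(a_{2j-1},a_{2j}))=0$. Applying Lemma \ref{lem:separate} to each factor in turn completes the induction.

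Consider the occupation measure $\xi(dt,dx)=\sum_i\delta_{L_i(t)}(dx)\,dt$. The mixed moments of the $J(\lambda,\kappa)$ are the Laplace transforms of its moment measures, so these measures agree for $L$ and $\tilde L$. By \eqref{eqn:sub} and Lemma \ref{lem:steep}(ii), the mass that $\xi$ gives to a compact set has an exponential tail. The moment measures therefore determine the law of $\xi$. Since $\xi$ determines the continuous ordered curves, $L$ and $\tilde L$ have the same law. This proves Theorem \ref{thm:formula}.

\section{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:strong}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Condition $L$ on $\mathcal T$. Under each extremal component, $L_1(t)/t$ has a deterministic limit. By the hypothesis, almost every component is steep. Theorem \ref{thm:formula} then provides $\mathcal T$-measurable parameters $(\gamma,x_0)$ that determine the component. Shifting an ensemble upwards by $x$ multiplies $M(a,b)$ by $e^{(a+b)x}$, and so adds $x$ to $x_0$. Thus two steep extremal $\alpha$-Gibbs ensembles with the same $\gamma$ differ in law by a deterministic vertical shift.

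Apply this to $\mathcal P^\alpha$. By (A2), $\mathcal P_1^\alpha(t)/t^2\to-2^{-1/2}$ in probability, so almost every component has $\gamma=2^{-1/2}$. Hence $\mathcal P^\alpha$ has the law of $L^\circ+X_0$, where $L^\circ$ is extremal and $X_0$ is independent of it. By independence, for all $k$, $t$ and $\delta>0$,
\[
\sup_z\Pr\big(|\mathcal A_k^\alpha(t)-z|<\delta\big)\leq\sup_z\Pr\big(|\sqrt2X_0-z|<\delta\big).
\]
The $k$th point of the Airy point process equals $-(3\pi k/2)^{2/3}+o(1)$ in probability \cite{Sos}. Let $t\to\infty$ using (A2), and then let $k\to\infty$. We find that the right side equals $1$ for every $\delta$. So $X_0$ is constant and $\mathcal P^\alpha$ is extremal.

By scaling, $\mathcal P^{\alpha,r}$ is a steep extremal $\alpha$-Gibbs ensemble with $\gamma=2^{-1/2}r^{-3}$. Every $\gamma>0$ occurs in this way. So almost every component of $L$ is a vertical shift of some $\mathcal P^{\alpha,r}$, as claimed.
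\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:strong}]
In Theorem \ref{thm:main} we have $L_1(t)/t^2\to-2^{-1/2}r^3$ almost surely, so $r=1$. The conditional law of $L-X$ given $\mathcal T$ is then the law of $\mathcal P^\alpha$. In particular, $L-X$ is independent of $X$.

Suppose that $\mathcal P_1^\alpha(t_0)+X$ has the law of $\mathcal P_1^\alpha(t_0)$. Then the characteristic function of $X$ equals $1$ near the origin, and so $X=0$.
\end{proof}

\end{document}
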